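\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\sm}{\mathrm{sm}}

\begin{document}
\title{Rational curves of unbounded canonical degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14J27; Secondary: 14J26, 14J28, 14H45}
\keywords{Rational curves, canonical degree, elliptic surfaces, torsion points}

\begin{abstract}
Ulmer conjectured that the rational curves on a smooth complex projective surface have bounded canonical degree. We disprove this conjecture, and with it the conjectural bound for the canonical degree of a curve in terms of its genus. The counterexamples include the plane blown up at ten points, which is the least possible number, and one-point blow-ups of a K3 surface and of an Enriques surface.
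\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective surface over $\C$. The \emph{canonical degree} of an irreducible curve $C\subseteq X$ is the intersection number $(C.K_X)$. We call $C$ \emph{rational} if its normalization is $\Pro^1$, so rational curves may be singular.

A rational curve is expected to move in a family of dimension $-(C.K_X)-1$. The existence of one with large canonical degree is therefore a highly overdetermined problem. Ulmer \cite{Ulmer} proposed that on a fixed surface this cannot happen; we follow the formulation in \cite[Conjecture 3.3]{GFP}.

\begin{conjecture}[Ulmer]\label{ConjU}
On each smooth complex projective surface, the canonical degrees of the rational curves are bounded above.
\end{conjecture}

This is the genus $0$ case of a problem studied in connection with bounded negativity; see \cite[Conjecture 1]{CF} and \cite[Section 5]{CR}.

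\begin{conjecture}[Linear bound in the genus]\label{ConjG}
For each smooth complex projective surface $X$ there are constants $A,B$ such that $(C.K_X)\le A(g-1)+B$ for all irreducible curves $C\subseteq X$, where $g$ is the geometric genus of $C$.
\end{conjecture}

The known results restrict the surface or the singularities of the curve. Miyaoka \cite{Miyaoka} proved Conjecture \ref{ConjG} for minimal surfaces of general type with $c_1^2>c_2$. Hao \cite{Hao} bounded the self-intersection of a curve from below in terms of its geometric genus, which gives Conjecture \ref{ConjU} for smooth curves. Further cases are in \cite{CF}. For a very general elliptic surface over $\Pro^1$ with a section and Kodaira dimension $1$, Ulmer \cite{Ulmer} showed that the only rational curves are the zero section and the singular fibres.

Conjecture \ref{ConjU} also has a role in Diophantine definability. Garcia-Fritz and Pasten \cite{GFP} deduce that $\Q$ is Diophantine in $\Q(z)$ from a conjecture on ranks together with the following special case.

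\begin{conjecture}[Degree of rational multisections]\label{ConjM}
Let $X\to\Pro^1$ be a smooth relatively minimal elliptic surface with a section and with Kodaira dimension $1$, and let $F$ be a fibre. Then $(C.F)$ is bounded as $C$ varies over the rational curves of $X$.
\end{conjecture}

Our main result is the following.

\begin{theorem}\label{ThmMain}
Conjectures \ref{ConjU} and \ref{ConjG} are false. More precisely, let $\zeta$ be a primitive fifth root of unity. Let $X$ be the blow-up of $\Pro^2$ at the point $(1:\zeta^2:1)$ and at the nine points obtained from
$$
(\omega:\zeta\omega^2:1),\qquad \omega^3=1,
$$
by cyclic permutations of the coordinates. Then $X$ contains rational curves of arbitrarily large canonical degree.
\end{theorem}

The number ten is optimal. A blow-up of $\Pro^2$ at nine or fewer points has an effective anticanonical divisor, so all but finitely many curves on it have $(C.K_X)\le 0$.

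The failure is not confined to surfaces covered by rational curves.

\begin{theorem}\label{ThmK3}
Let $E$ be the elliptic curve $w^2=x^3-x$ and let $S$ be the Kummer surface of $E\times E$. There is a point $p\in S$ at which rational curves of $S$ attain arbitrarily large multiplicity. Hence Conjecture \ref{ConjU} fails for the blow-up of $S$ at $p$. The same statements hold for an Enriques quotient of $S$.
\end{theorem}

On a surface of positive irregularity the rational curves are contracted by the Albanese map, and Conjecture \ref{ConjU} is immediate. The remaining surfaces of Kodaira dimension at most $0$ are birationally rational, K3 or Enriques. Thus the conjecture fails in each of these three classes.

We do not decide Conjecture \ref{ConjM}, and the conditional theorem of \cite{GFP} is unaffected. However, Conjecture \ref{ConjM} can no longer be regarded as an instance of a principle valid on all surfaces. In fact it fails as soon as simple elliptic singularities are allowed, even for curves that avoid them.

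\begin{theorem}\label{ThmW}
There is a Weierstrass fibration $W\to\Pro^1$ defined over $\Q$, with fibre class $F$, such that:
\begin{itemize}
\item[(i)] $K_W\sim F$, and the singularities of $W$ are two simple elliptic points and possibly some rational double points;
\item[(ii)] $W$ contains rational curves $C$ defined over $\Q$, not passing through the two elliptic points, with $(C.F)$ arbitrarily large.
\end{itemize}
\end{theorem}

The surface $W$ is a degeneration of smooth elliptic surfaces of Kodaira dimension $1$. The proof also gives a counterexample to Conjecture \ref{ConjU} in which the surface and the curves are defined over $\Q$.

All three theorems come from one construction. We find rational multisections of a genus one fibration that meet a fixed fibre in many torsion points. A suitable multiplication map sends all these points to a single point. It does not increase the degree over the base, so blowing up that point gives a large canonical degree. The multisections come from one-parameter subgroups for a \emph{different} group structure on the surface, and this is why they have more torsion points than a dimension count allows.

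Several ingredients have precedents. Bogomolov and Tschinkel applied multiplication maps to rational multisections in \cite{BT1}. Collapsing a finite set by self-maps is the idea of Belyi's theorem, and it is carried out with torsion points in \cite{BT2}. The pencil in Section \ref{SecHalphen} is of the type studied by Dolgachev, Laface, Persson and Urz\'ua \cite{DLPU}. Section \ref{SecKummer} uses the pencil of cubics on a Kummer surface considered by Kuwata and Wang \cite{KW}. Controlling the action of an automorphism on one rational curve of such a surface is an idea used by Dinh and Oguiso \cite{DO}.

\section{Preliminaries on genus one fibrations}

\subsection{The group law near a fibre}\label{SecGroup}

Let $\pi\colon Y\to\Pro^1$ be a relatively minimal genus one fibration on a smooth projective surface. We do not assume that it has a section. We use the following facts due to Kodaira \cite{Kodaira}; see also \cite{SS}.

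A non-multiple fibre $F_0$ has a component of multiplicity one. Let $p$ be a point of the smooth locus $F_0^{\sm}$. Over a small disc we can choose a holomorphic section through $p$. The locus where $\pi$ is smooth then becomes a holomorphic family of commutative groups over the disc, with this section as zero. If $F_0$ has type $I_n$ with $n\ge1$, then it is reduced and $F_0^{\sm}\simeq\C^\times\times\Z/n\Z$. Any other singular non-multiple fibre is additive, and then $F_0^{\sm}\simeq\C\times\Phi$ with $\#\Phi\le4$.

\begin{lemma}\label{LemmaReduced}
Suppose that $(\Z/3\Z)^2$ acts on $Y$, preserving each fibre and acting freely on a general one. Then every non-multiple fibre is reduced.
\end{lemma}

\begin{proof}
The group acts on a general fibre by translations. Near a non-multiple fibre $F_0$, the orbit of the local zero section consists of nine distinct sections killed by $3$. The kernel of multiplication by $3$ is \'etale over the disc, so these sections are disjoint. Hence $F_0^{\sm}$ has nine points killed by $3$, and $F_0$ is not additive.
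\end{proof}

\subsection{Images of rational multisections}

Let $U\subseteq\Pro^1$ be the open set over which $\pi$ is smooth. Let $\mu\colon Y\dashrightarrow Y$ be a rational map over $\Pro^1$ which restricts to a finite \'etale endomorphism of $\pi^{-1}(U)$. Let $\nu\colon\Pro^1\to Y$ be birational onto its image, and suppose that $u=\pi\circ\nu$ is non-constant. The map $\mu\circ\nu$ extends to a morphism from $\Pro^1$ onto a rational curve $C\subseteq Y$. Let $k$ be its degree.

For $b\in\Pro^1$ we write
$$
r_b(u)=\sum_{u(P)=b}(e_P(u)-1),
$$
where $e_P(u)$ is the ramification index. By Riemann--Hurwitz, $\sum_b r_b(u)=2\deg(u)-2$.

\begin{lemma}\label{LemmaImage}
With this notation, the following hold.
\begin{itemize}
\item[(i)] For a fibre $F$ we have $(C.F)=\deg(u)/k$.
\item[(ii)] If $\mu\circ\nu$ sends $m$ distinct points to $p$, then $\mult_p(C)\ge m/k$.
\item[(iii)] Suppose that $r_b(u)\le N$ for all $b\in U$, and that $\sum_{b\notin U}r_b(u)<2\deg(u)-2$. Then $k\le N$.
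\end{itemize}
\end{lemma}

\begin{proof}
Let $\widetilde C$ be the normalization of $C$. We have maps $\rho\colon\Pro^1\to\widetilde C$ of degree $k$ and $u'\colon\widetilde C\to\Pro^1$ with $u=u'\circ\rho$. This gives (i). In (ii), at least $m/k$ points of $\widetilde C$ lie above $p$.

For (iii), work over $U$. The pull-back of $\mu$ to $\widetilde C$ is a finite \'etale cover of $\widetilde C$. Since $\nu$ is birational onto its image, $(\rho,\nu)$ identifies $u^{-1}(U)$ with a connected component of this cover. Thus $\rho$ is \'etale over $U$. By hypothesis, $u$ is ramified at some point $P$ with $b=u(P)\in U$. Then $u'$ is ramified at $\rho(P)$, so $u$ is ramified at all $k$ points of $\rho^{-1}(\rho(P))$. Hence $k\le r_b(u)\le N$.
\end{proof}

\section{Tangencies with one-parameter subgroups}

\subsection{A local bound}

Write $I_P$ for the local intersection multiplicity at $P$. Let $\delta$ be a nowhere vanishing vector field on a smooth surface, and let $R$ be a smooth curve tangent to $\delta$. Let $G$ be a curve not containing $R$, with local equation $g$ at a point $P\in R\cap G$. On $R$, the function $\delta g$ vanishes at $P$ to order $I_P(R,G)-1$. Restricting the local ring modulo $(g,\delta g)$ to $R$ gives
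\begin{equation}\label{EqLocal}
I_P(R,G)-1\le I_P(g,\delta g).
\end{equation}

\subsection{The multiplicative case}

\begin{lemma}\label{LemmaTorus}
Let $G$ be a reduced plane curve of degree $e$, let $a>e$, and let $R\subseteq(\C^\times)^2$ be the curve $x=y^a$. Then
$$
\sum_{P\in R\cap G}(I_P(R,G)-1)\le e^2.
$$
\end{lemma}

\begin{proof}
Take $\delta=ax\partial_x+y\partial_y$. Let $g$ be a squarefree equation for $G$, with any factors $x$ and $y$ removed. Both $g$ and $\delta g$ have degree at most $e$. A common irreducible factor would define a $\delta$-invariant curve meeting the torus. Such a curve has equation $x=cy^a$, and so has degree $a>e$, which is impossible. Now apply \eqref{EqLocal} and B\'ezout's theorem.
\end{proof}

\subsection{The elliptic case}\label{SecLattes}

Let $E$ be an elliptic curve and let $x\colon E\to\Pro^1$ be the quotient by $\pm1$. Put
$$
q=(x,x)\colon E\times E\to\Pro^1\times\Pro^1.
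$$
This map is branched along eight lines, which we call the \emph{branch lines}. The class $H=q^*\mathcal O(2,2)$ is ample and $H^2=32$.

Let $\Lambda_a\subseteq E\times E$ be the graph of multiplication by $a$. Then $(\Lambda_a.H)=4a^2+4$. The image $q(\Lambda_a)$ is the graph of the Latt\`es map $L_a$, defined by $L_a(x(P))=x(aP)$.

\begin{lemma}\label{LemmaEll}
Let $G\subseteq\Pro^1\times\Pro^1$ be a reduced curve of type $(2,2)$ containing no branch line, and let $a\ge3$. Then $\Lambda_a\not\subseteq q^*G$ and
$$
\sum_{P\in\Lambda_a\cap q^*G}(I_P(\Lambda_a,q^*G)-1)\le32.
$$
\end{lemma}

\begin{proof}
The divisor $G'=q^*G$ is reduced. Its components have $H$-degree at most $32<4a^2+4$, so none is a translate of $\Lambda_a$. Let $\delta$ be a non-zero translation-invariant vector field tangent to $\Lambda_a$. Applying $\delta$ to local equations of $G'$ defines a section of $\mathcal O(G')|_{G'}$. No component of $G'$ is $\delta$-invariant, so this section has finitely many zeros. Their total multiplicity is $H^2=32$, and \eqref{EqLocal} gives the result.
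\end{proof}

\section{A Halphen pencil}\label{SecHalphen}

\subsection{Three conics}

Let $\zeta$ be a primitive fifth root of unity and put
$$
Q_1=xy-\zeta z^2,\qquad Q_2=yz-\zeta x^2,\qquad Q_3=zx-\zeta y^2.
$$
We use the same letter for a form and for the curve it defines. The smooth conics $Q_1$ and $Q_2$ meet at $(0:1:0)$ and at the three points $(\omega:\zeta\omega^2:1)$ with $\omega^3=1$. These four points are distinct, so the intersections are transverse. None of them lies on $Q_3$, since $\zeta^3\ne1$.

By cyclic symmetry, the sextic $Q_1Q_2Q_3$ has twelve nodes. Three are the coordinate vertices. The other nine form the set $\Sigma$ of nine points in Theorem \ref{ThmMain}. In the affine chart $z=1$ we have
\begin{equation}\label{EqCubes}
(x^3,y^3)\in\{(1,\zeta^3),\ (\zeta^3,1),\ (\zeta^{-3},\zeta^{-3})\}\qquad\text{for }(x,y)\in\Sigma.
\end{equation}
In particular, the point $p=(1:\zeta^2:1)$, which lies on $Q_3$, is not in $\Sigma$.

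The set $\Sigma$ lies on the cubic
$$
\Gamma=x^3+y^3+z^3-\gamma xyz,\qquad \gamma=(2+\zeta^3)/\zeta.
$$
This cubic is smooth because $|\gamma|<3$. Let $Y$ be the blow-up of $\Pro^2$ at $\Sigma$. Consider the linear maps
$$
\tau(x,y,z)=(y,z,x),\qquad \sigma(x,y,z)=(x,\omega y,\omega^2z),\qquad s(x,y,z)=(z,y,x),
$$
where $\omega$ is a primitive cube root of unity. They fix the forms $Q_1Q_2Q_3$ and $\Gamma$, and they lift to $Y$.

\begin{lemma}\label{LemmaHalphen}
The function $Q_1Q_2Q_3/\Gamma^2$ defines a relatively minimal genus one fibration $\pi\colon Y\to\Pro^1$ with fibres $F\sim-2K_Y$. The fibre $F_0$ over $0$ has type $I_3$, with nodes at the coordinate vertices. All fibres over $\C^\times$ are reduced, and at most nine of them are singular. Moreover, $\tau$ acts on each smooth fibre as a translation of order $3$.
\end{lemma}

\begin{proof}
The strict transforms of $Q_1Q_2Q_3$ and $\Gamma^2$ belong to $|-2K_Y|$. They have no common component and $K_Y^2=0$, so they are disjoint and $\pi$ is a morphism. The fibre $F_0$ is a triangle. It is connected and reduced, so $\pi$ has connected fibres. Adjunction shows that the general fibre has genus one. Every fibre component has canonical degree $0$, so $\pi$ is relatively minimal.

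The exceptional curves are bisections. Hence each fibre is the strict transform of a sextic in the pencil, and a multiple fibre must come from the square of a cubic. If the pencil contained a square other than $\Gamma^2$, every member would be a product of two cubics. This is false for $Q_1Q_2Q_3$. So the only multiple fibre is over $\infty$.

The maps $\sigma$ and $\tau$ generate a group $(\Z/3\Z)^2\subseteq\mathrm{PGL}_3(\C)$. Its non-trivial elements have distinct eigenvalues, and therefore have finitely many fixed points on $Y$. The group thus acts freely on a general fibre. This proves the claim about $\tau$, and Lemma \ref{LemmaReduced} gives reducedness. Finally, $Y$ has topological Euler characteristic $12$, of which $F_0$ accounts for $3$. So there are at most nine other reduced singular fibres.
\end{proof}

\subsection{Multiplication maps}

The involution $s$ fixes the line $x=z$ pointwise. This line passes through $p\in F_0$ and is not a component of $F_0$, so its strict transform meets every fibre. Hence $s$ acts on each smooth fibre by $P\mapsto c-P$ for some $c$. For odd $n\ge1$ define
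$$
\mu_n(P)=\frac{n+1}{2}\,P-\frac{n-1}{2}\,s(P)
$$
on the smooth fibres. The coefficients add up to $1$, so this does not depend on a choice of origin. We obtain a rational map $\mu_n\colon Y\dashrightarrow Y$, finite \'etale over the smooth fibres.

Let $\mathcal T$ be the set of points $(x:y:1)\notin\Sigma$ such that $x$ and $y$ are roots of unity of odd order. We view it as a subset of $Y$.

\begin{lemma}\label{LemmaCollapse}
For each finite subset of $\mathcal T\cap F_0$, there is an odd $n$ such that $\mu_n$ is defined on this subset and sends it to $p$.
\end{lemma}

\begin{proof}
Use the local group law of Section \ref{SecGroup}, with zero section through $p$. Since $s(p)=p$, the map $s$ acts on $F_0^{\sm}$ as $-1$. Therefore $\mu_n$ extends over $F_0^{\sm}$ and acts there as multiplication by $n$. It remains to show that all points of $\mathcal T\cap F_0$ have odd order.

The identity component of $F_0^{\sm}$ is $Q_3$ with two vertices removed. The map
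$$
(\zeta y^2:y:1)\longmapsto y/\zeta^2
$$
identifies it with $\C^\times$ and sends $p$ to $1$, so it is a group isomorphism. Thus the points of $\mathcal T\cap Q_3$ have odd order. By continuity, $\tau$ acts on $F_0^{\sm}$ as translation by an element killed by $3$. It preserves $\mathcal T$ and permutes the three components cyclically, so the claim holds on all of them.
\end{proof}

\subsection{Monomial curves}

Let $a\ge64$ with $a\equiv4\pmod{20}$, and consider the plane curve parametrized by
$$
\nu(w)=(w^a:w:1).
$$
It has degree $a$. Since $a\not\equiv0,1\pmod5$, it avoids $\Sigma$ by \eqref{EqCubes}. So we may regard $\nu$ as a map to $Y$, and $u=\pi\circ\nu$ has degree $6a$.

\begin{lemma}\label{LemmaMonomial}
The map $\nu$ sends at least $(7a-2)/2$ distinct points into $\mathcal T\cap F_0$. For every odd $n$, the map $\mu_n\circ\nu$ has degree at most $36$ onto its image.
\end{lemma}

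\begin{proof}
The points $w=0,\infty$ are sent to nodes of $F_0$. For $w\in\C^\times$, the conditions that $\nu(w)$ lie on $Q_1,Q_2,Q_3$ are, respectively,
$$
w^{a+1}=\zeta,\qquad w^{2a-1}=\zeta^{-1},\qquad w^{a-2}=\zeta.
$$
No two have a common solution, because the curve avoids $\Sigma$. The exponents $a+1$ and $2a-1$ are odd, so all solutions of the first two equations have odd order. Since $a-2\equiv2\pmod4$, half of the solutions of the third have odd order. This gives
$$
(a+1)+(2a-1)+\frac{a-2}{2}=\frac{7a-2}{2}
$$
points, as claimed.

We now check the hypotheses of Lemma \ref{LemmaImage}(iii). The fibre $u^{-1}(0)$ has $4a$ distinct points, so $r_0(u)=2a$. All other fibres of $u$ lie in $\C^\times$. By Lemma \ref{LemmaTorus}, the curve meets $\Gamma$ in at least $3a-9$ distinct points, so $r_\infty(u)\le3a+9$. For $b\in\C^\times$, Lemmas \ref{LemmaHalphen} and \ref{LemmaTorus} give $r_b(u)\le36$. Therefore
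$$
\sum_{b\notin U}r_b(u)\le2a+(3a+9)+9\cdot36=5a+333<12a-2.
$$
Lemma \ref{LemmaImage}(iii) applies with $N=36$.
\end{proof}

\section{A pencil with two torsion fibres}\label{SecPencil}

\subsection{The surface}

In this section $E$ is the curve $y^2+y=x^3-x^2$, and $T=(0,0)$ is its rational point of order $5$. For $j=1,2$, let $D_j\subseteq\Pro^1\times\Pro^1$ be the image of
\begin{equation}\label{EqDj}
P\longmapsto(x(P),x(P+jT)).
\end{equation}
Since $2jT\ne0$, this map is injective and its derivative does not vanish. So $D_j$ is a smooth curve of type $(2,2)$ isomorphic to $E$.

The point of $D_1$ with parameter $P$ lies on $D_2$ exactly when $P+T=\pm(\pm P+2T)$ for some choice of signs. This says that
\begin{equation}\label{EqBase}
P\in(T+E[2])\cup(3T+E[2]).
\end{equation}
We get eight distinct points, so $D_1$ and $D_2$ meet transversally. None of these points lies on a branch line, and their parameters on both curves are torsion.

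Let $Y'$ be the blow-up of these eight points. The pencil spanned by $D_1,D_2$ makes $Y'$ a relatively minimal rational elliptic surface $\pi'\colon Y'\to\Pro^1$ over $\Q$. We take the exceptional curve given by $P=T$ as the zero section $O$, and we choose the coordinate $t$ so that $D_1,D_2$ lie over $t=0,1$. The torsion points of the fibre $D_j$ are then the images of the torsion points of $E$ under \eqref{EqDj}.

\begin{lemma}\label{LemmaMembers}
Every member of the pencil is reduced and contains no branch line.
\end{lemma}

\begin{proof}
This is clear for $D_1$. Any other member cuts out on $D_1$ the eight base points, each with multiplicity one. Since $D_1$ is ample, each component of the member passes through a base point. Hence it has multiplicity one and is not a branch line.
\end{proof}

\subsection{The multisections}

Put $p_j=O\cap D_j$ for $j=1,2$.

\begin{lemma}\label{LemmaTwoFibres}
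Let $a\ge11$ with $a\equiv1\pmod5$. There is a rational curve $C\subseteq Y'$ defined over $\Q$, of degree at least $(a^2+1)/16$ over the base, that meets $D_j$ only at $p_j$ for $j=1,2$. Each branch of $C$ at $p_j$ is transverse to $D_j$.
\end{lemma}

\begin{proof}
Let $R$ be the graph of $L_a$. The point of $D_j$ with parameter $P$ lies on $R$ if and only if
$$
(a-1)P=jT\qquad\text{or}\qquad(a+1)P=-jT.
$$
As $a\equiv1\pmod5$, no point of \eqref{EqBase} satisfies these equations for $j=1$. So $R$ avoids the base points, and we regard it as a curve in $Y'$. Its parametrization by $x$ gives a map $u\colon\Pro^1\to\Pro^1$ of degree $d=2a^2+2$ to the base.

The two equations have no common solution, since one would force $2ajT=0$. Together they have $(a-1)^2+(a+1)^2=d$ solutions, all torsion. Thus $u$ is unramified over $0$ and $1$, and $R\cap D_j$ consists of torsion points.

Choose $n$ killing all these points, and let $C$ be the image of $R$ under multiplication by $n$ on $Y'$. Then $C$ meets $D_j$ only at $p_j$. The map $u$ factors through the normalization of $C$, which is therefore unramified over $0$ and $1$. This gives transversality.

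By Lemmas \ref{LemmaEll} and \ref{LemmaMembers} we have $r_b(u)\le32$ for all $b$. There are at most $12$ singular fibres, and $12\cdot32<2d-2$. By Lemma \ref{LemmaImage}, the degree of $C$ over the base is at least $d/32$.
\end{proof}

\section{A Kummer surface}\label{SecKummer}

\subsection{A non-linear involution}

In this section $E$ is the curve $w^2=f(x)$ with $f(x)=x^3-x$, and $A=E\times E$. We write $(x,y)$ for the coordinates on the target of $q\colon A\to\Pro^1\times\Pro^1$. The function field of $A/\pm1$ is $\C(x,y,t)$, where $t^2=f(x)/f(y)$. Put
$$
g=2x^2+y^2+y-2,\qquad h=x^2(3y-1)+(y-1)^2.
$$
Expanding in a variable $\lambda$ gives the identity
$$
f(\lambda x)f(y)-f(x)f(1+\lambda(y-1))=x(y-1)\,\lambda(\lambda-1)(h\lambda+g).
$$
A general point $(x,y)$ lies on one cubic $f(x)=cf(y)$, and this cubic passes through $(0,1)$. By the identity, the line through these two points meets the cubic again at
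\begin{equation}\label{EqPhi}
\varphi(x,y)=(\lambda x,\ 1+\lambda(y-1)),\qquad\lambda=-g/h.
\end{equation}
So $\varphi$ is a birational involution of the plane that preserves $f(x)/f(y)$. Letting it fix $t$, we obtain a birational involution of $A/\pm1$. We need two properties that can be read off from \eqref{EqPhi}:
\begin{itemize}
\item[(a)] if $x$ is finite and $y=\infty$, then $\lambda=-1$ and $\varphi(x,\infty)=(-x,\infty)$;
\item[(b)] at points of the conic $g=0$ where $h\ne0$, the value of $\varphi$ is $(0,1)$.
\end{itemize}

\subsection{Hyperelliptic curves with many torsion points}

The image of $\Lambda_a$ in $A/\pm1$ is a rational curve parametrized by $x$. For all large $a$, the map $\varphi$ sends it birationally onto another rational curve. Let $B_a\subseteq A$ be the preimage of this new curve.

Since $A$ contains no rational curve, $B_a$ is irreducible. Its normalization $\widetilde B_a$ is a double cover of the $x$-line, and the covering involution is induced by $-1$. The composite $\widetilde B_a\to A\to\Pro^1\times\Pro^1$ is given by $\varphi(x,L_a(x))$.

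\begin{lemma}\label{LemmaB}
For all large $a$, the curve $B_a$ contains $(P,0)$ for every non-zero $P\in E[a]$, and $\widetilde B_a$ has genus at least $2$.
\end{lemma}

\begin{proof}
If $P\in E[a]$ is non-zero, then $L_a(x(P))=\infty$. By (a), the curve $q(B_a)$ contains $(-x(P),\infty)$. Now $-x(P)=x(\iota P)$, where $\iota(x,w)=(-x,\sqrt{-1}\,w)$ is an automorphism of $E$. As $B_a$ is symmetric, it contains $(\iota P,0)$. The first claim follows because $\iota$ permutes $E[a]$.

The closure of the conic $g=0$ is an irreducible curve of type $(2,2)$, whose only point at infinity is $(\infty,\infty)$. By Lemma \ref{LemmaEll}, the graph of $L_a$ meets it in at least $2a^2-14$ distinct points. Only finitely many points of the conic satisfy $h=0$, since $g(0,-2)=0\ne h(0,-2)$. So by (b), for large $a$ at least two points of $\widetilde B_a$ map into $q^{-1}(0,1)$.

This set is a single $2$-torsion point of $A$, because $f(0)=f(1)=0$. Hence $B_a$ is singular. A curve of geometric genus one in $A$ is a translate of an elliptic subgroup, and so is smooth. Thus $\widetilde B_a$ has genus at least $2$.
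\end{proof}

\begin{lemma}\label{LemmaIsogeny}
Let $n$ be odd and let $\psi_n(P,P')=(nP,P')$. For $a$ as in Lemma \ref{LemmaB}, the map $B_a\to\psi_n(B_a)$ is birational.
\end{lemma}

\begin{proof}
Its degree is the number of $v\in\ker\psi_n$ with $B_a+v=B_a$. Translation by such a $v$ induces an automorphism of $\widetilde B_a$. This curve is hyperelliptic of genus at least $2$, so its hyperelliptic involution, which is induced by $-1$, commutes with every automorphism. Hence $2v=0$. As $n$ is odd, $v=0$.
\end{proof}

\section{The main results}

\subsection{The plane blown up at ten points}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
We use the notation of Section \ref{SecHalphen}. The surface $X$ is the blow-up of $Y$ at $p$. Let $a\ge64$ with $a\equiv4\pmod{20}$. By Lemmas \ref{LemmaCollapse} and \ref{LemmaMonomial}, there is an odd $n$ such that $\mu_n\circ\nu$ sends at least $(7a-2)/2$ distinct points to $p$. Let $C$ be the image of this map and let $k\le36$ be its degree. Since $F\sim-2K_Y$, Lemma \ref{LemmaImage} gives
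$$
(C.K_Y)=-\frac{3a}{k},\qquad\mult_p(C)\ge\frac{7a-2}{2k}.
$$
The strict transform $C'\subseteq X$ is a rational curve, and
$$
(C'.K_X)=(C.K_Y)+\mult_p(C)\ge\frac{a-2}{2k}\ge\frac{a-2}{72}.
$$
This is unbounded as $a$ grows. So Conjecture \ref{ConjU} is false, and Conjecture \ref{ConjG} fails already for $g=0$.
\end{proof}

\subsection{K3 and Enriques surfaces}

\begin{proof}[Proof of Theorem \ref{ThmK3}]
We use the notation of Section \ref{SecKummer}. Fix $Q\in E$ of order $3$, and let $p\in S$ be the image of $(Q,0)$. Let $n$ be large and odd, and put $a=3n$.

The $n^2$ solutions of $nP=Q$ are non-zero points of $E[a]$. By Lemma \ref{LemmaB} the points $(P,0)$ lie on $B_a$, and $\psi_n$ sends all of them to $(Q,0)$. By Lemma \ref{LemmaIsogeny}, the curve $\psi_n(B_a)$ has at least $n^2$ branches at $(Q,0)$.

Let $C\subseteq S$ be the curve induced by $\psi_n(B_a)$. It is dominated by $B_a/\pm1$, so it is rational. The map $A\dashrightarrow S$ is a local isomorphism at $(Q,0)$, so $\mult_p(C)\ge n^2$. Since $K_S=0$, the strict transform of $C$ in the blow-up at $p$ has canonical degree at least $n^2$.

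Now let $e\in E[2]$ be non-zero. The involution $(P,P')\mapsto(P+e,-P'+e)$ acts without fixed points on $A/\pm1$, and hence on $S$. The quotient is an Enriques surface. The quotient map is \'etale, so the image of $C$ is a rational curve of multiplicity at least $n^2$ at the image of $p$. The canonical class of an Enriques surface is numerically trivial, and we conclude as before.
\end{proof}

\subsection{The Weierstrass fibration}

\begin{proof}[Proof of Theorem \ref{ThmW}]
We use the notation of Section \ref{SecPencil}. The rational elliptic surface $Y'$ has a minimal Weierstrass equation
$$
y^2=x^3+\alpha(t)x+\beta(t)
$$
with $\alpha,\beta\in\Q[t]$ of degrees at most $4$ and $6$. Put $\ell=t(t-1)$. Let $W$ be the Weierstrass fibration with fundamental line bundle $\mathcal O(3)$ defined by
$$
y^2=x^3+\ell^4\alpha(t)x+\ell^6\beta(t).
$$
Then $K_W$ is the pull-back of $\mathcal O(3)\otimes\mathcal O(-2)$, so $K_W\sim F$.

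Away from $t=0,1$, the substitution $(x,y)\mapsto(\ell^2x,\ell^3y)$ identifies the Weierstrass model of $Y'$ with $W$. Thus $W$ has only rational double points there. Over each of $t=0,1$, the only singular point of $W$ is $x=y=0$. Because the fibres $D_1,D_2$ of $Y'$ are smooth, these two points are simple elliptic singularities of degree $1$. This proves (i).

Let $C$ be a curve given by Lemma \ref{LemmaTwoFibres}. It is not the zero section, as its degree over the base exceeds $1$. At each point of its normalization above $t=0,1$, the function $\ell$ has a simple zero. At such a point $C$ meets the zero section, so $x$ has a pole of order at least $2$. Therefore $\ell^2x$ does not vanish there, and the image of $C$ in $W$ avoids both elliptic singularities. Its degree over the base is at least $(a^2+1)/16$, which proves (ii).
\end{proof}

Finally, let $X'$ be the blow-up of $Y'$ at $p_1$ and $p_2$. The curves of Lemma \ref{LemmaTwoFibres} have multiplicity $(C.F)$ at both points, and $K_{Y'}\sim-F$. Their strict transforms in $X'$ therefore have canonical degree
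$$
-(C.F)+2(C.F)\ge\frac{a^2+1}{16}.
$$
This is the counterexample over $\Q$ announced in the introduction.

\end{document}
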